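# Polylogarithmic fluctuations for internal DLA on supercritical percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that internal diffusion limited aggregation on the infinite cluster of supercritical bond percolation in $\mathbb Z^d$, $d\ge2$, stays within a power of $\log r$ of a Euclidean ball of radius $r$. This holds throughout the supercritical phase, and the open edges may carry independent conductances. It improves the error $o(r)$ in the known shape theorem. The proof uses a positive harmonic height coordinate, in the spirit of recent work of Nyström on parabolic measure. Comparison with this coordinate improves the decay of the Green function of a ball by one power, which controls both the mean and the fluctuations of the aggregate. We also show that, if edges are closed with positive probability, the error is at least of order $\log r$ infinitely often. Thus only the power of the logarithm can be improved.

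## 1. Introduction and statement of the main results

The shape theorem of Lawler, Bramson and Griffeath [18] asserts that internal diffusion limited aggregation (IDLA) on $\mathbb Z^d$ is asymptotically round. In this model, which goes back to Meakin and Deutch [20] and to Diaconis and Fulton [10], particles leave the origin one at a time, and each performs a random walk until it finds a vacant site. Lawler [17] bounded the deviation from a ball of radius $r$ by $r^{1/3}$, up to logarithms. Asselah and Gaudillière [3, 4] and Jerison, Levine and Sheffield [15, 16] reduced this to $O(\log r)$ for $d=2$ and $O(\sqrt{\log r})$ for $d\ge3$. The latter order is sharp [5].

Much less is known in a disordered medium. On the supercritical percolation cluster, Shellef [23] proved that the aggregate asymptotically contains a ball. Duminil-Copin, Lucas, Yadin and Yehudayoff [11] supplied the matching outer bound. The resulting error is $o(r)$, and we know of no earlier quantitative bound. The lattice proofs need the Green function of a ball near its boundary, with an accuracy of about one lattice spacing. They obtain it from the expansion of the lattice Green function.

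Quantitative homogenization on the cluster was developed by Armstrong and Dario [2], Dario [7] and Gu [14], whose estimates we use. Dario and Gu [8] determined the Green function of the whole cluster with relative error $|x|^{-1+\epsilon}$. For boundary estimates in periodic media we refer to Avellaneda and Lin [6] and to Shen and Zhuge [22].

Our starting point is an idea in Nyström's study [21] of parabolic measure for spatially periodic operators. There a corrector is used to build a positive solution that differs from the height above the boundary by a bounded amount. Comparing a Green function with this *height coordinate* gains one inverse power of the scale, and the gain closes a sum of squares. We show that the same gain, on the percolation cluster, is what the fluctuation problem for IDLA requires.

### 1.1. The environment and the aggregate

Let $d\ge2$ and $0<\lambda\le1$. The nearest-neighbour edges of $\mathbb Z^d$ carry i.i.d. conductances
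$$a(x,y)=a(y,x)\in\{0\}\cup[\lambda,1].$$
An edge is *open* if its conductance is positive. We assume that $\mathfrak p=\mathbb P(a>0)$ exceeds the bond percolation threshold $\mathfrak p_c(d)$. Let $\mathcal C$ be the infinite open cluster and let $\theta=\mathbb P(0\in\mathcal C)$. Set
$$\mathcal Lf(x)=\frac1{4d}\sum_{y\sim x}a(x,y)\bigl(f(y)-f(x)\bigr),\qquad x\in\mathcal C .$$
Let $(X_n)$ be the Markov chain with transition matrix $I+\mathcal L$. Its pauses do not affect the aggregate, so for $a\in\{0,1\}$ we obtain IDLA driven by simple random walk. In a fixed environment, $\mathbf P$ and $\mathbf E$ refer to the walks, and a subscript indicates the starting point.

Suppose that $0\in D\subset\mathcal C$, and take independent walks from the origin. Put $A^D(0)=\emptyset$. Stop the $k$-th walk at the first site $Y_k$ that it visits outside $A^D(k-1)$. If $Y_k\in D$, add this site to obtain $A^D(k)$. Otherwise put $A^D(k)=A^D(k-1)$ and call the walk *discarded*. The IDLA aggregate is $A(k)=A^{\mathcal C}(k)$. If none of the first $k$ walks is discarded, then $A^D(k)=A(k)$.

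We write $B(y,r)$ for the open Euclidean ball, and
$$B_r=B(0,r),\qquad D_r=\mathcal C\cap B_r,\qquad V(r)=\theta|B_r|,\qquad N_r=\lfloor V(r)\rfloor,$$
where $|B_r|$ is the Lebesgue volume.

### 1.2. Statement of the main results

All statements in this subsection hold for $\mathbb P$-almost every environment with $0\in\mathcal C$. The exponents depend only on $d$ and the law of the conductances.

**Theorem 1.1.** *There is $b<\infty$ such that, for all sufficiently large $r$,*
$$\mathbf P\Bigl(D_{r-(\log r)^b}\subset A(N_r)\subset D_{r+(\log r)^b}\Bigr)\ge1-e^{-(\log r)^2/2}.$$

**Corollary 1.2.** *Almost surely, for all sufficiently large $r$,*
$$D_{r-(\log r)^{b+1}}\subset A(N_r)\subset D_{r+(\log r)^{b+1}}.$$

Proposition 7.1 shows that no exponent below one is possible when $\mathfrak p<1$. We do not determine the optimal exponent.

Theorem 1.1 combines an inner and an outer estimate. The first is stated for aggregates with discarded walks, because the proof of the second uses it in that form.

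**Theorem 1.3.** *There is $b_0<\infty$ with the following property. Put $\ell=(\log r)^{b_0}$. For all sufficiently large $r$ and every $D$ with $D_r\subset D\subset\mathcal C$,*
$$\mathbf P\bigl(D_{r-\ell}\not\subset A^D(N_r)\bigr)\le r^{d+1}e^{-(\log r)^2}.$$

**Theorem 1.4.** *There is $b_1<\infty$ with the following property. Put $H=(\log r)^{b_1}$. For all sufficiently large $r$,*
$$\mathbf P\bigl(A(N_r)\not\subset D_{r+4H}\bigr)\le r^{d+2}e^{-(\log r)^2}.$$

### 1.3. Discussion of the proofs

*The Green function.* Let $g$ be the Green function of a ball of radius about $r$, with pole $z$ near the boundary. The interior decay $|x-z|^{2-d}$ is too weak for our purposes. It bounds $\sum|\nabla g|$ only by $r$, and in low dimensions it bounds $\sum g^2$ only by a power of $r$. The height coordinate of a supporting half-space improves the decay to $|x-z|^{1-d}$, and both sums become polylogarithmic. In [21] the comparison is made by the boundary Harnack principle. We use optional stopping instead, as in the study of walks in cones [9]. This requires no regularity of the cluster near the sphere.

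*The mean value property.* The bound on $\sum|\nabla g|$ and a two-scale expansion show that $\sum_{D_\rho}g$ equals $V(\rho)g(0)$ up to a polylogarithmic error. On the lattice this role is played by the divisible sandpile of Levine and Peres [19].

*The aggregate.* The bound on $\sum g^2$ controls the fluctuations. Here we adapt the lattice arguments. Our product martingales are a form of the concentration estimates in [4] and of the harmonic martingales in [15]. The principle that a particle cannot cross a sparsely occupied region appears in [4, 11, 15].

### 1.4. Organization of the paper

Section 2 collects the known estimates that we use. Section 3 introduces the height coordinate and bounds the Green function, and Section 4 proves the mean value property. Sections 5 and 6 contain the inner and outer estimates. The lower bound is proved in Section 7.

## 2. Technical tools

Write $\nabla_if(x)=f(x+e_i)-f(x)$. The adjoint of $\nabla_i$ is $\nabla_i^*f(x)=f(x-e_i)-f(x)$. Put
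$$c_i(x)=\frac{a(x,x+e_i)}{4d}\mathbf 1_{\mathcal C}(x),\qquad \mathcal E(f,g)=\sum_{x\in\mathbb Z^d}\sum_ic_i\,\nabla_if\,\nabla_ig .$$
Any product containing a factor $c_i(x)=0$ is read as zero. If $f$ or $g$ has finite support, then $\mathcal E(f,g)=-\sum_{\mathcal C}f\mathcal Lg$. The letter $e$ denotes an open edge of $\mathcal C$, and $|\nabla f(e)|$ is the absolute increment of $f$ across it.

**Convention on constants.** The positive constants $c,C,s$ depend only on $d$ and the law of the conductances. The letter $K$ stands for $(\log r)^m$, where $m$ has the same dependence and may increase from one occurrence to the next. A subscript fixes the value. Estimates containing $K$ are asserted for $r\ge r_0$, where $r_0$ may depend on the environment. The exponents $m$ never depend on $b_0$ or $b_1$.

### 2.1. Percolation and homogenization

The following facts are standard; see [1], [12] and [13, Chapters 7 and 8].

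**Proposition 2.1.** *For $t\ge1$,*
$$\mathbb P(\mathcal C\cap B_t=\emptyset)+\mathbb P\bigl(0\notin\mathcal C,\ 0\text{ is joined to }\mathbb Z^d\setminus B_t\bigr)\le Ce^{-ct}.$$
*If $t\ge C|x-y|$, the probability that $x,y\in\mathcal C$ but no open path of length at most $t$ joins them is at most $Ce^{-ct}$.*

**Proposition 2.2.** *There are a constant $\bar a>0$ and a corrector $\chi:\mathcal C\to\mathbb R^d$, defined up to an additive constant, such that $\Psi(x)=x+\chi(x)$ satisfies $\mathcal L\Psi=0$ and the following hold.*

*(i) For $x,y\in\mathbb Z^d$ and $u\ge1$,*
$$\mathbb P\bigl(x,y\in\mathcal C,\ |\chi(x)-\chi(y)|>u\log^{1/2}(2+|x-y|)\bigr)\le Ce^{-cu^s}.$$

*(ii) Let $q_{ij}=c_i(\delta_{ij}+\nabla_i\chi_j)-\bar a\delta_{ij}$ on $\mathbb Z^d$. For every lattice cube $Q$ and $u\ge1$,*
$$\mathbb P\Bigl(\Bigl|\sum_Qq_{ij}\Bigr|>u|Q|^{1/2}\Bigr)\le Ce^{-cu^s}.$$

*(iii) There is an almost surely finite $\mathcal X$ such that, if $\mathcal X\le t\le R/2$ and $\mathcal Lf=0$ in $D_R$, then*
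$$\inf_{\gamma\in\mathbb R}\ t^{-d}\sum_{D_t}|f-\gamma|^2\le C(t/R)^2\max_{D_R}|f|^2 .$$

Part (i) is the main theorem of [7]. Part (ii) is the spatial average estimate for the centered flux in [14], with the normalized indicator of a cube as kernel. Part (iii) is the lowest-order case of the large-scale regularity theorem of [2]. Note that $\mathcal L\Psi=0$ gives
$$\sum_i\nabla_i^*q_{ij}=0\quad\text{on }\mathbb Z^d. \tag{2.1}$$

### 2.2. The environment at a fixed scale

From now on $0\in\mathcal C$ and $\chi(0)=0$. For $x\in\mathbb Z^d$, let $\pi(x)$ be a nearest point of $\mathcal C$.

**Lemma 2.3.** *There is $m_0$ such that, almost surely for all large $r$, the following hold with $\kappa=(\log r)^{m_0}$.*

*(a) For $x\in\mathbb Z^d\cap B_{r^2}$ we have $|\pi(x)-x|\le\kappa$, and $\pi(x)$ is joined to each $\pi(x+e_i)$ by an open path of length at most $\kappa$.*

*(b) $|\chi|\le\kappa$ on $D_{r^2}$.*

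*(c) For every lattice cube $Q\subset B_{r^2}$,*
$$\Bigl|\sum_Qq_{ij}\Bigr|+\Bigl|\sum_Q(\mathbf 1_{\mathcal C}-\theta)\Bigr|\le\kappa|Q|^{1/2}.$$

*Proof.* The number of points, pairs and cubes involved is polynomial in $r$. Use Proposition 2.1 with $t\simeq(\log r)^2$, and Proposition 2.2 with $u=(\log r)^{2/s}$. Then (a), (b) and the flux bound in (c) fail with probability at most $r^Ce^{-c(\log r)^2}$.

For the density, let $Z_x$ be the indicator that $x$ is joined to the complement of $B(x,t)$. Outside an event of probability $r^Ce^{-ct}$, we have $Z_x=\mathbf 1_{\mathcal C}(x)$ throughout $B_{r^2}$. Also $|\mathbb EZ_x-\theta|\le Ce^{-ct}$. Split $Q$ into at most $Ct^d$ residue classes, on each of which the $Z_x$ are independent. By Hoeffding's inequality, the sum over one class deviates from its mean by more than $|Q|^{1/2}\log r$ with probability at most $2e^{-2(\log r)^2}$.

The Borel–Cantelli lemma now gives the result for integer $r$. Increasing $m_0$ gives it for real $r$. ∎

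We fix an environment in which Lemma 2.3 and Proposition 2.2(iii) hold. As in [2], we extend functions from the cluster to the lattice. If $f$ is supported in $D_{3r}$, put $\hat f=f\circ\pi$ on $\mathbb Z^d\cap B_{4r}$ and $\hat f=0$ elsewhere. Then $\hat f=f$ on $\mathcal C$, and (a) gives
$$|\nabla_i\hat f(x)|\le\sum_{e\subset B(x,3\kappa)}|\nabla f(e)|,\qquad\|\hat f\|_1\le K\|f\|_1. \tag{2.2}$$

### 2.3. Estimates for the killed walk

For $S\subset\mathcal C$, let $\tau_S$ be the exit time from $S$, and put $p_n^S(x,y)=\mathbf P_x(X_n=y,\ \tau_S>n)$. This kernel is symmetric.

**Lemma 2.4.** *Let $x\in S\subset D_{3r}$. Then*
$$p_n^S(x,y)\le K(n+1)^{-d/2},\qquad n\ge0, \tag{2.3}$$
$$\mathbf P_x\Bigl(\max_{k\le n\wedge\tau_S}|X_k-x|\ge t\Bigr)\le2d\,e^{-t^2/(Kn)},\qquad n\ge1,\ t\ge0. \tag{2.4}$$
*If $S=\mathcal C\cap B(y,t)$ and $t\ge\kappa$, then*
$$\mathbf E_x\tau_S\ge K^{-1}\bigl((t-\kappa)^2-(|x-y|+\kappa)^2\bigr)_+. \tag{2.5}$$

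*Proof.* Apply the Nash inequality of $\mathbb Z^d$ to $\hat f$ and use (2.2). For $f$ supported in $S$ this gives
$$\|f\|_2^{2+4/d}\le K\mathcal E(f,f)\|f\|_1^{4/d}.$$
Let $f_n=p_n^S(x,\cdot)$ and $\alpha_n=\|f_n\|_2^2$. The holding probabilities are at least $1/2$, so the killed transition matrix has spectrum in $[0,1]$. Hence
$$\alpha_n-\alpha_{n+1}\ge\mathcal E(f_n,f_n)\ge\alpha_n^{1+2/d}/K .$$
It follows that $\alpha_n\le K(n+1)^{-d/2}$. The semigroup property and the Cauchy–Schwarz inequality give (2.3).

The process $\Psi(X_{k\wedge\tau_S})$ is a martingale with increments at most $1+2\kappa$, and it stays within $\kappa$ of $X_{k\wedge\tau_S}$. Azuma's maximal inequality, applied to each coordinate, proves (2.4) for $t\ge4\kappa$. For smaller $t$ the bound is trivial.

Finally, $\mathcal L|\Psi-y|^2\le(1+2\kappa)^2$ on $S$. Optional stopping gives (2.5). ∎

We shall also use the discrete Caccioppoli identity, which is verified edge by edge. For finitely supported $\eta$,
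$$\mathcal E(\eta f,\eta f)=\mathcal E(f,\eta^2f)+\sum_{x,i}c_i(x)f(x)f(x+e_i)\,|\nabla_i\eta(x)|^2. \tag{2.6}$$

## 3. The height coordinate and the Green function

In this section and the next,
$$z\in\mathcal C,\qquad r/2\le|z|<R\le2r,\qquad\delta=1+R-|z|.$$
Write $\tau=\tau_{D_R}$ and
$$G_R(x,y)=\sum_{n\ge0}p_n^{D_R}(x,y),\qquad g=G_R(\cdot,z).$$
Then $g=0$ off $D_R$, $\mathcal Lg=-\mathbf 1_{\{z\}}$ in $D_R$, and $\sum_xg(x)=\mathbf E_z\tau$.

With $\nu=z/|z|$, define the height coordinate
$$\Phi(x)=R+1+\kappa-\nu\cdot\Psi(x).$$
It satisfies $\mathcal L\Phi=0$. By Lemma 2.3(b),
$$0\le R+1-\nu\cdot x\le\Phi(x)\le R+1-\nu\cdot x+2\kappa\qquad\text{on }D_{R+1}. \tag{3.1}$$
Thus $\Phi(X_{n\wedge\tau})$ is a nonnegative martingale, and $\Phi(z)\le K\delta$.

**Lemma 3.1.** *For all $n\ge0$, we have $\mathbf P_z(\tau>n)\le K\delta(n+1)^{-1/2}$.*

*Proof.* Let $x\in D_R$ and $n,h\ge1$. By (2.4), we can choose $t=K_1\sqrt n$ so that
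$$\mathbf P_x(\tau>n,\ |X_n-x|\ge t)\le1/8 .$$
By (3.1), the set $\{y\in D_R\cap B(x,t):\Phi(y)<h\}$ lies in a slab of width $h$. It therefore has at most $Ct^{d-1}h$ points. Together with (2.3), this gives
$$\mathbf P_x\bigl(\tau>n,\ \Phi(X_n)<h\bigr)\le\tfrac18+K_2hn^{-1/2}.$$
For $n\ge n_0:=(8K_2)^2$ take $h=\sqrt n/(8K_2)$. The right-hand side is then $1/4$.

Split the event $\{\tau>2n\}$ according to whether $\Phi(X_{2n})\ge h$. Use optional stopping on the first part and the Markov property at time $n$ on the second. We obtain
$$\mathbf P_z(\tau>2n)\le\frac{\Phi(z)}h+\frac14\mathbf P_z(\tau>n).$$
Thus $\beta_n=\sqrt n\,\mathbf P_z(\tau>n)$ satisfies $\beta_{2n}\le K\delta+\beta_n/2$ for $n\ge n_0$. Also $\beta_n\le K$ for $n\le2n_0$. Hence $\beta_n\le K\delta$ along powers of two, and monotonicity of $\mathbf P_z(\tau>n)$ completes the proof. ∎

**Proposition 3.2.** *For every $x\in\mathbb Z^d$,*
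$$\hat g(x)\le K\delta\,(1+|x-z|)^{1-d}. \tag{3.2}$$

*Proof.* By Lemma 2.3(a), it suffices to treat $x\in D_R$. Apply Lemma 3.1 to the first half of the path and (2.3) to the second half. This gives
$$p_n^{D_R}(z,x)\le K\delta(n+1)^{-(d+1)/2}.$$
Let $K_3$ be the constant in (2.4), and put $n_1=|x-z|^2/(K_3(\log r)^2)$. The terms with $n\ge n_1$ sum to at most $K\delta(1+n_1)^{(1-d)/2}$, which has the required size. By (2.4), each term with $n<n_1$ is at most $2de^{-(\log r)^2}$. There are at most $16r^2$ such terms, so their sum is at most $r^{1-d}$. ∎

Put $w(x)=r^d(1+|x|)^{-d}$.

**Lemma 3.3.** *For $r/2\le\rho\le2r$ and $h\ge1$,*
$$\sum_xg^2\le K\delta^2,\qquad\sum_x\hat g\le K\delta r,\qquad\sum_{||x|-\rho|\le h}\hat g\le K\delta h. \tag{3.3}$$
*Moreover,*
$$\sum_xw\,|\nabla\hat g|\le K\delta. \tag{3.4}$$

*Proof.* To obtain (3.3), sum (3.2) over the $O(\log r)$ dyadic annuli about $z$. For the last sum, note that the shell has at most $Cht^{d-1}$ lattice points in $B(z,t)$ when $t\ge1$.

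For (3.4), first let $t\ge16$. Apply (2.6) to $g$, with a cutoff $\eta$ that equals one on $\{t-1\le|x-z|\le2t+1\}$, is supported in $\{t/2\le|x-z|\le4t\}$, and satisfies $|\nabla\eta|\le C/t$. Since $\mathcal E(g,\eta^2g)=\eta(z)^2g(z)=0$, the energy of $g$ on the annulus is at most $Kt^{d-2}(\delta t^{1-d})^2$. By the Cauchy–Schwarz inequality, the sum of $|\nabla g(e)|$ over the annulus is at most $K\delta$. Edges near $z$ are covered directly by (3.2). Summing over dyadic $t$, we get
$$\sum_e|\nabla g(e)|\le K\delta. \tag{3.5}$$

In $D_{r/4}$ the function $g$ is harmonic and bounded by $K\delta r^{1-d}$. Apply Proposition 2.2(iii) at radius $4t$, and then (2.6) to $g-\gamma$. For $\mathcal X+2\le t\le r/32$ this yields
$$\sum_{e\subset B_t}|\nabla g(e)|\le K\delta\,(t/r)^d .$$
The estimate extends to all $t\ge1$. For larger $t$ it follows from (3.5), and for smaller $t$ from the fact that $\mathcal X+2\le\log r$ when $r$ is large.

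By (2.2), we conclude that $\sum_{B_t}|\nabla\hat g|\le K\delta(t/r)^d$ for all $t\ge1$. Summing over dyadic $t\le8r$ proves (3.4). ∎

## 4. The mean value property

We first write the flux and the centered density as discrete divergences.

**Lemma 4.1.** *There are convolution operators $M,T_1,\dots,T_d$ with finitely supported kernels such that*
$$I=M+\sum_k\nabla_k^*T_k .$$
*For $f=q_{ij}$ and for $f=\mathbf 1_{\mathcal C}-\theta$, they satisfy*
$$|Mf|\le K/r,\qquad|T_kf|\le K\qquad\text{in }B_{4r}.$$

*Proof.* Let $\Theta_k=I+\nabla_k^*$ be the shift. Define $M_0=I$ and
$$M_{m+1}=\prod_k\tfrac12\bigl(I+\Theta_k^{2^m}\bigr)M_m .$$
Then $M_m$ averages over a cube of side $2^m$. Since $d\ge2$, Lemma 2.3(c) gives $|M_mf|\le\kappa2^{-m}$ in $B_{r^2/2}$ whenever $2^m\le r$. We have
$$I-\tfrac12\bigl(I+\Theta_k^{2^m}\bigr)=-\tfrac12\nabla_k^*\bigl(I+\Theta_k+\dots+\Theta_k^{2^m-1}\bigr).$$
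Telescoping in $k$ therefore gives $M_m-M_{m+1}=\sum_k\nabla_k^*U_{m,k}M_m$. Here the kernel of $U_{m,k}$ has $\ell^1$ norm at most $2^m$ and is supported in $[0,2^m]^d$. Choose $m_1$ with $r/2<2^{m_1}\le r$, and set $M=M_{m_1}$ and $T_k=\sum_{m<m_1}U_{m,k}M_m$. ∎

**Proposition 4.2.** *If $r/2\le\rho\le|z|$, then*
$$\Bigl|V(\rho)g(0)-\sum_{x\in D_\rho}g(x)\Bigr|\le K\delta. \tag{4.1}$$

*Proof.* Let $F$ be the radial $C^{1,1}$ function on $\mathbb R^d$ that vanishes outside $B_\rho$ and has radial derivative
$$F'(t)=-\frac{(\rho^d-1)t}{d}\quad(t\le1),\qquad F'(t)=-\frac{\rho^dt^{1-d}-t}{d}\quad(1\le t\le\rho).$$
Then
$$-\Delta F=\rho^d\mathbf 1_{B_1}-\mathbf 1_{B_\rho},\qquad|D^2F|+r^{-1}|DF|\le Cw. \tag{4.2}$$
We write $\partial_jF$ for its ordinary derivatives, and set
$$J=\sum_{x\in\mathbb Z^d}\sum_i\partial_iF(x)\,\nabla_i\hat g(x).$$
We evaluate $J$ in two ways and then pass from the lattice to the cluster.

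*Step 1. The two-scale expansion.* On $\mathcal C$ put $\widetilde F=F+\sum_j\chi_j\partial_jF$. This function vanishes off $D_\rho$, and $\rho\le|z|<R$. Hence
$$\mathcal E(\widetilde F,g)=\widetilde F(z)=0 .$$
On the open edges of $\mathcal C$, Lemma 2.3(b) and (4.2) give
$$\nabla_i\widetilde F=\sum_j(\delta_{ij}+\nabla_i\chi_j)\,\partial_jF+O(Kw).$$
On these edges $\nabla_ig=\nabla_i\hat g$. By the definition of $q$ and (3.4),
$$0=\bar aJ+\sum_{x,i,j}q_{ij}\,\partial_jF\,\nabla_i\hat g+O(K\delta). \tag{4.3}$$

We treat the middle term with a skew-symmetric flux potential, as is usual in homogenization. Put $\sigma^j_{ik}=T_kq_{ij}-T_iq_{kj}$. Lemma 4.1 and (2.1) give
$$q_{ij}=Mq_{ij}+\sum_k\nabla_k^*\sigma^j_{ik}.$$
The contribution of $Mq_{ij}$ to (4.3) is $O(K\delta)$, by (4.2) and (3.4). After summation by parts, the remaining contribution is
$$\sum_{x,i,j,k}\sigma_{ik}^j(x)\Bigl(\partial_jF(x)\,\nabla_k\nabla_i\hat g(x)+\nabla_k\partial_jF(x)\,\nabla_i\hat g(x+e_k)\Bigr).$$
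The first part vanishes because $\sigma^j_{ik}=-\sigma^j_{ki}$. The second is $O(K\delta)$, again by (4.2) and (3.4). Thus
$$J=O(K\delta). \tag{4.4}$$

*Step 2. Passage to the continuum.* Let $\check g$ be the multilinear interpolation of $\hat g$. Then
$$\partial_i\check g=\sum_x\nabla_i\hat g(x)\,\psi_i(\cdot-x),$$
where $\psi_i\ge0$ has integral one and is supported in $[-1,1]^d$. By (4.2) and (3.4),
$$J=\int DF\cdot D\check g+O(K\delta)=\rho^d\int_{B_1}\check g-\int_{B_\rho}\check g+O(K\delta).$$
On $B_1$ we have $|\check g-g(0)|\le C\sum_{|x|\le2d}|\nabla\hat g|\le K\delta r^{-d}$, by (3.4). The integral of $\check g$ over $B_\rho$ differs from $\sum_{B_\rho}\hat g$ by at most the sum of $\hat g$ over $\{||x|-\rho|\le\sqrt d\}$. This is at most $K\delta$ by (3.3). Combining these facts with (4.4), we obtain
$$|B_\rho|\,g(0)-\sum_{x\in\mathbb Z^d\cap B_\rho}\hat g(x)=O(K\delta). \tag{4.5}$$

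*Step 3. The density of the cluster.* Put $f=\mathbf 1_{\mathcal C}-\theta$ and $v=\mathbf 1_{B_\rho}\hat g$. Lemma 4.1 gives
$$\sum_{D_\rho}g-\theta\sum_{B_\rho}\hat g=\sum_xfv=\sum_x(Mf)\,v+\sum_{x,k}(T_kf)\,\nabla_kv .$$
The right-hand side is bounded in absolute value by
$$K\Bigl(r^{-1}\sum_x\hat g+\sum_x|\nabla\hat g|+\sum_{||x|-\rho|\le1}\hat g\Bigr).$$
This is at most $K\delta$ by Lemma 3.3, since $w\ge c$ on $B_{4r}$. Multiplying (4.5) by $\theta$ now proves (4.1). ∎

## 5. Proof of the inner estimate

**Lemma 5.1.** *Let $S\subset D$ be a finite set containing $0$ and $z$. Let $h(x)$ be the probability that the walk from $x$ visits $z$ before leaving $S$. Then, for every $N\ge1$,*
$$\mathbf P\bigl(z\notin A^D(N)\bigr)\le\exp\Bigl(-\frac12\Bigl[Nh(0)-\sum_Sh\Bigr]+\frac14\sum_Sh^2\Bigr).$$

*Proof.* Let $Y_k'$ be the position of the $k$-th walk at the first time when it is outside $A^D(k-1)$, outside $S$, or at $z$. By optional stopping, the conditional expectation of $h(Y_k')$ given the earlier walks is $h(0)$. Hence
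$$\mathbf E\prod_{k\le N}\bigl(1-\tfrac12h(Y_k')\bigr)=\bigl(1-\tfrac12h(0)\bigr)^N\le e^{-Nh(0)/2}.$$
Suppose that $z\notin A^D(N)$. Then no $Y_k'$ equals $z$, and each $Y'_k$ in $S$ is the site added by the $k$-th walk. These sites are distinct, and $h=0$ off $S$. On this event the product is therefore at least
$$\prod_{x\in S}\bigl(1-\tfrac12h(x)\bigr)\ge\exp\Bigl(-\frac12\sum_Sh-\frac14\sum_Sh^2\Bigr).$$
Here we used $\log(1-u)\ge-u-u^2$ for $0\le u\le1/2$. Markov's inequality completes the proof. ∎

*Proof of Theorem 1.3.* Write $N=N_r$. It suffices to prove that
$$\mathbf P\bigl(z\notin A^D(N)\bigr)\le e^{-(\log r)^2}\qquad\text{for every }z\in D_{r-\ell}. \tag{5.1}$$

There are finitely many $z$ with $|z|<r_0$. Fix a finite set $S$ containing an open path from $0$ to each of them. Then $h(0)>0$ in Lemma 5.1, so the probability decays exponentially in $N$. This gives (5.1) for these $z$ when $r$ is large.

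Now let $r'=|z|\ge r_0$. We apply Sections 2–4 at scale $r'$, with
$$\kappa'=(\log r')^{m_0},\qquad R=r'+3\kappa',\qquad\rho=r'.$$
For the moment $K$ denotes a power of $\log r'$, and $\delta\le K$. By (2.5),
$$\sum_{D_R}g=\mathbf E_z\tau_{D_R}\ge r'/K .$$
Proposition 4.2 and the shell estimate in (3.3) show that
$$\Bigl|V(r')g(0)-\sum_{D_R}g\Bigr|\le K .$$
After increasing $r_0$ if necessary, it follows that $V(r')g(0)\ge r'/K$. In addition, $1\le g(z)\le K$ and $\sum g^2\le K$. All these bounds remain true when $\log r'$ is replaced by $\log r$.

Take $b_0>m_0$, so that $D_R\subset D_r\subset D$ for large $r$. Since $r\ge r'+\ell$ and $d\ge2$,
$$N-V(r')\ge\frac{2\ell}{r'}V(r')-1\ge\frac{\ell}{r'}V(r').$$
Consequently,
$$Ng(0)-\sum_{D_R}g\ge\ell/K-K .$$
Apply Lemma 5.1 with $S=D_R$, for which $h=g/g(z)$. It gives
$$\mathbf P\bigl(z\notin A^D(N)\bigr)\le\exp(K-\ell/K).$$
This implies (5.1) if $b_0$ is large enough. ∎

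## 6. Proof of the outer estimate

Keep $\ell$ as in Theorem 1.3. Let $H=(\log r)^{b_1}$, where $b_1>m_0$ will be chosen at the end. Put
$$N=N_r,\qquad\rho=r-\ell,\qquad R=r+4H,\qquad D=D_R,$$
$$\Sigma=\{y\in\mathcal C:\ r+2H\le|y|<r+2H+1\}.$$
We first show that $A^D(N)$ is sparse near $\Sigma$, and then that no walk can cross a sparse region.

### 6.1. Sparseness outside the ball

**Lemma 6.1.** *There is $K_*$ such that, for each $y\in\Sigma$,*
$$\mathbf P\Bigl(D_\rho\subset A^D(N),\ \ |A^D(N)\cap B(y,H/2)|>K_*\ell H^{d-1}\Bigr)\le e^{-(\log r)^2}.$$

*Proof.* Let $T=\mathcal C\cap B(y,H)$ and $h=\sum_{z\in T}G_R(\cdot,z)$. Every $z\in T$ satisfies $\rho\le|z|<R$ and $1+R-|z|\le4H$. We need three estimates for $h$.

First, (2.5) gives
$$h(x)\ge\mathbf E_x\tau_T\ge H^2/K\qquad\text{for }x\in\mathcal C\cap B(y,H/2). \tag{6.1}$$
Second, summing (3.2) over $T$ gives $h(x)\le KH^{d+1}(H+|x-y|)^{1-d}$. Therefore
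$$\sum_Dh^2\le KH^{d+4}. \tag{6.2}$$
Third, $N-V(\rho)\le C\ell r^{d-1}$ and $G_R(0,z)\le KHr^{1-d}$ for $z\in T$. Summing Proposition 4.2 over $T$, we obtain
$$Nh(0)-\sum_{D_\rho}h\le K\ell H^{d+1}. \tag{6.3}$$

The function $h$ is superharmonic in $D$ and vanishes outside $D$. Thus the conditional expectation of $h(Y_k)$ given the earlier walks is at most $h(0)$. With $t=H^{-3}$, it follows that
$$\mathbf E\prod_{x\in A^D(N)}(1+th(x))=\mathbf E\prod_{k\le N}(1+th(Y_k))\le e^{tNh(0)}.$$
Use Markov's inequality and the bound $\log(1+u)\ge u-u^2$ for $u\ge0$. Outside an event of probability $e^{-(\log r)^2}$,
$$\sum_{A^D(N)}h\le Nh(0)+t\sum_Dh^2+t^{-1}(\log r)^2 .$$
Suppose also that $D_\rho\subset A^D(N)$. Then (6.2), (6.3) and $d+1\ge3$ give
$$\sum_{A^D(N)\setminus D_\rho}h\le K\ell H^{d+1}.$$
Since $B(y,H/2)$ does not meet $D_\rho$, the lemma follows from (6.1). ∎

### 6.2. Crossing a sparse region

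Call a set *sparse* if it has at most $K_*\ell H^{d-1}$ points in $B(y,H/2)$ for every $y\in\Sigma$.

**Lemma 6.2.** *If $b_1$ is large enough, then for every sparse set $U\subset D$,*
$$\mathbf P_0(X_{\tau_U}\notin D)\le(2d+1)e^{-(\log r)^2}.$$

*Proof.* On the event in question, the walk reaches $\Sigma$ at some point $y\in U$, and then remains in $U$ until it leaves $B(y,H/2)$. Put $S=U\cap B(y,H/2)$. By the strong Markov property, it suffices to bound $\mathbf P_y(|X_{\tau_S}-y|\ge H/2)$.

By (2.3), we have $\mathbf P_x(\tau_S>n)\le K|S|n^{-d/2}$ for all $x\in S$. This is at most $e^{-1}$ for some integer $n\le K\ell H^{2-2/d}$. Iterating $\lceil(\log r)^2\rceil$ times, we find $n'\le K\ell H^{2-2/d}$ such that
$$\mathbf P_y(\tau_S>n')\le e^{-(\log r)^2}.$$
On the other hand, (2.4) gives
$$\mathbf P_y\bigl(\tau_S\le n',\ |X_{\tau_S}-y|\ge H/2\bigr)\le2d\exp\Bigl(-\frac{H^{2/d}}{K\ell}\Bigr).$$
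Choose $b_1$ so that $H^{2/d}\ge K\ell(\log r)^2$. ∎

*Proof of Theorem 1.4.* By Theorem 1.3 and Lemma 6.1, the set $A^D(N)$ is sparse outside an event of probability $(r^{d+1}+|\Sigma|)e^{-(\log r)^2}$. If it is sparse, so is $A^D(k-1)$ for every $k\le N$.

The $k$-th walk is independent of $A^D(k-1)$. By Lemma 6.2, the probability that $A^D(k-1)$ is sparse and the $k$-th walk is discarded is at most $(2d+1)e^{-(\log r)^2}$. Sum over $k\le N$. With probability at least $1-r^{d+2}e^{-(\log r)^2}$, no walk is discarded, and then $A(N)=A^D(N)\subset D_{r+4H}$. ∎

### 6.3. Proof of the main theorem

*Proof of Theorem 1.1 and Corollary 1.2.* Take $b=1+\max\{b_0,b_1\}$. Theorem 1.1 follows from Theorem 1.3 with $D=\mathcal C$, together with Theorem 1.4.

The failure probabilities are summable over integer $r$. By the Borel–Cantelli lemma, the inclusions in Theorem 1.1 hold almost surely for all large integers. Since $A(N_r)$ increases with $r$, they hold for all large real $r$ with $b+1$ in place of $b$. ∎

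## 7. Further results and remarks

### 7.1. A logarithmic lower bound

Dead ends in the cluster force fluctuations that are larger, for $d\ge3$, than those on the full lattice.

**Proposition 7.1.** *Suppose that $\mathfrak p_c<\mathfrak p<1$. There is $c>0$ such that the following holds almost surely on $\{0\in\mathcal C\}$. For every large integer $r$ there are a time $n$ and sites $y\in A(n)$ and $y'\in\mathcal C\setminus A(n)$ with*
$$r\le|y|\le2r,\qquad|y'|\le|y|-c\log r .$$
*In particular, Corollary 1.2 is false for every exponent smaller than one.*

*Proof.* Put $m=\lceil c\log r\rceil$ and $t=\lceil(\log r)^2\rceil$. Consider the sites $y=ke_1$, where $k\in[r,2r]$ is a multiple of $4t$. Let $E_y$ be the event that the following three conditions hold.

1. The $m$ edges of the segment from $y$ to $y'=y-me_1$ are open.
2. All other edges touching $y-e_1,\dots,y-me_1$ are closed.
3. The site $y$ is joined to the complement of $B(y,t)$ inside the half-space $\{x_1\ge k\}$.

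These conditions concern disjoint sets of edges. The third has probability bounded below, because a half-space has the same percolation threshold as $\mathbb Z^d$; see [13]. Hence $\mathbb P(E_y)\ge r^{-1/2}$ if $c$ is small and $r$ is large.

The events $E_y$ are independent, and there are at least $r/(5t)$ of them. By the Borel–Cantelli lemma, one of them occurs for every large $r$. By Proposition 2.1 and the same lemma, the corresponding site $y$ lies in $\mathcal C$, and therefore so does $y'$.

Let $n$ be the time at which $y$ joins the aggregate. It is finite by Corollary 1.2. Every open path from $0$ to $y'$ passes through $y$, so $y'\notin A(n)$.

Finally, write $n=N_{\bar r}$. Since $y\in A(n)$ and $y'\notin A(n)$, Corollary 1.2 gives $\bar r\simeq r$. Any two balls $D_{r_1}\subset A(n)\subset D_{r_2}$ satisfy $r_2-r_1\ge c\log r$, which proves the last assertion. ∎

### 7.2. The role of the hypotheses

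**Remark 7.2.** In the proof of Theorem 1.1, independence of the conductances enters only through Lemma 2.3 and Proposition 2.2(iii). The theorem therefore holds in any fixed environment with a harmonic coordinate $\Psi$ satisfying those conclusions. The height coordinate and the estimate (3.2) need only parts (a) and (b) of Lemma 2.3.

**Remark 7.3.** The exponent $b$ produced by the proof is far from the lower bound one. We used the worst local behaviour of the environment at every site, and this costs a power of $\log r$ in most steps. Finding the exact order of the fluctuations would require a finer treatment of rare traps.
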